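\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[The exact H\"older exponent]{The exact H\"older exponent for elliptic equations with measurable coefficients and power-type weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the best H\"older exponent in the De Giorgi--Nash theorem in every dimension $n\geq3$, for measurable symmetric matrices with eigenvalues in $[K^{-1},K]$ and all $K$ in an interval $(1,K_0(n)]$. The exponent is attained, and it is given by an explicit first-order boundary value problem. The same problem gives the best exponent at the origin in the presence of a power-type weight, with no restriction on $K$ in the plane. For all $n$ and $K$ it gives the least degree of a homogeneous solution.
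\end{abstract}

\maketitle

\section{Introduction and main results}

This paper is concerned with the exact value of the H\"older exponent for linear elliptic equations with measurable coefficients, with or without a power-type weight. There are two new ingredients. The first is an extremal solution, obtained from a scalar ordinary differential equation. The second is a monotonicity formula that is an equality on this solution. It couples the energy carried by each level set with the decreasing rearrangement of the solution on spheres. We state the results first in arbitrary dimension and then in the plane.

\subsection{The elliptic equations in arbitrary dimension}
Let $n\geq2$ and $B_r=B_r(0)\subset\mathbb R^n$. We consider bounded solutions of
\begin{equation}\label{eq}
\dv(wA\nabla u)=0\quad\text{in }B_1,\qquad w=|x|^{\theta},\quad \theta>2-n,
\end{equation}
where $A(x)$ is measurable, symmetric and satisfies
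\begin{equation}\label{ell}
K^{-1}|\xi|^2\leq A(x)\xi\cdot\xi\leq K|\xi|^2\quad\text{for a.e. $x$ and all }\xi\in\mathbb R^n .
\end{equation}
The unweighted equation is included when $n\geq3$.

For $\theta=0$, solutions are H\"older continuous by the theorem of De Giorgi and Nash \cite{DG,N}. In the plane, Piccinini and Spagnolo \cite{PS} proved that the best exponent is $1/K$; see \cite{R} for refinements. Finding the best exponent for $n\geq3$ is a well-known open problem, see \cite{Mo}. The Harnack inequality of Bombieri and Giusti \cite{BG} gives the lower bound $e^{-C_nK}$, and Guerra \cite{G} recently showed that exponential decay in $K$ does occur. To our knowledge, the exact value has not been known for any $n\geq3$ and $K>1$.

For $\theta\neq0$, H\"older continuity goes back to Fabes, Kenig and Serapioni \cite{FKS}. Miao and Zhao \cite{MZ} extended the estimate at the origin to nonlinear equations with anisotropic weights, and drew attention to the fact that these exponents are not explicit. For $\theta=2$ and scalar coefficients depending only on $x/|x|$, Dong, Li and Yang \cite{DLY} expressed the exponent through an eigenvalue on the sphere and applied it to the insulated conductivity problem. Their separation of variables is not available for general $A$.

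Let $W^{1,2}(B_1,w)$ be the completion of the smooth functions in the weighted Sobolev norm. A function $u$ in this space is a weak solution of \eqref{eq} if $\int wA\nabla u\cdot\nabla\varphi=0$ for all $\varphi\in C_0^\infty(B_1)$. The weight $w$ is $2$-admissible. We may therefore use the weighted Poincar\'e and Caccioppoli inequalities, local boundedness, continuity and the strong maximum principle, see \cite{FKS,HKM}.

To define the exponent, put
\[
\nu=n-2+\theta>0,\qquad c_1=\tfrac12(K+K^{-1}),\qquad c_2=\tfrac12(K-K^{-1}),
\]
so that $c_1^2-c_2^2=1$. For $\alpha>0$, let $\beta=\alpha+\nu$ and
\begin{equation}\label{H}
\begin{gathered}
\rho(\omega)=\sqrt{\alpha^2\cos^2\omega+\beta^2\sin^2\omega},\\
H(\omega)=c_1(\alpha\cos^2\omega+\beta\sin^2\omega)+c_2\rho(\omega).
\end{gathered}
\end{equation}
By Lemma \ref{profile} below, there is exactly one $\alpha>0$ for which the problem
\begin{equation}\label{ode}
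\begin{cases}
\omega'(\phi)=H(\omega)-(n-2)\cot\phi\,\sin\omega\cos\omega,\\
\omega(0)=0,\qquad \omega(\pi/2)=\pi/2
\end{cases}
\end{equation}
has a solution that is analytic at $\phi=0$. We denote this number by $\alpha_*=\alpha_*(n,\theta,K)$.

\begin{theorem}\label{main}
For $n\geq2$ and $\theta>2-n$, there is $K_0=K_0(n,\theta)>1$ with the following property. If $1<K\leq K_0$, then every bounded weak solution of \eqref{eq}--\eqref{ell} satisfies
\begin{equation}\label{est}
|u(x)-u(0)|\leq C|x|^{\alpha_*}\osc_{B_1}u\quad\text{for all }x\in B_{1/2},
\end{equation}
where $C=C(n,\theta,K)$. The exponent $\alpha_*$ cannot be increased.
\end{theorem}

The optimality follows from the next theorem, in which $K$ is arbitrary.

\begin{theorem}\label{hom}
Let $n\geq2$, $\theta>2-n$ and $K>1$.

$(a)$ There is a matrix $A$, homogeneous of degree zero and satisfying \eqref{ell}, for which \eqref{eq} has a nonzero weak solution that is homogeneous of degree $\alpha_*$.

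$(b)$ If $A$ is homogeneous of degree zero and satisfies \eqref{ell}, and \eqref{eq} has a nonzero weak solution that is homogeneous of degree $\gamma>0$, then $\gamma\geq\alpha_*$.
\end{theorem}

When $\theta=0$, Theorem \ref{main} can be applied at every point. This gives the analogue of the Piccinini--Spagnolo theorem.

\begin{corollary}\label{cor}
Let $n\geq3$ and $1<K\leq K_0(n,0)$. Under \eqref{ell}, every weak solution of $\dv(A\nabla u)=0$ belongs to $C^{0,\alpha_*}_{\rm loc}$ with $\alpha_*=\alpha_*(n,0,K)$, and no larger exponent has this property.
\end{corollary}

\begin{remark}\label{exp}
The number $\alpha_*$ is analytic in $K$. At $K=1$ it solves $\alpha(\alpha+\nu)=n-1$. For $\theta=0$ we have
\[
\alpha_*=1-C_n(K-1)+O\big((K-1)^2\big),\qquad
C_n=\frac1{|\mathbb S^{n-1}|}\int_{\mathbb S^{n-1}}\sqrt{1+n(n-2)x_n^2}.
\]
In particular $C_3=1+\frac{\log(2+\sqrt3)}{2\sqrt3}\approx1.38$. The planar extremal matrix has the radial direction as an eigenvector. Its analogue for $n\geq3$ gives the slope $2(n-1)/n$, which is smaller than $C_n$. For large $K$ we have $\alpha_*\leq Ce^{-cK}$, in agreement with \cite{G}.
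\end{remark}

\begin{remark}
For $n\geq3$ our answer is not complete. We prove \eqref{est} for every $K$ at which an explicit one-dimensional quadratic form is nonnegative and an explicit weight is positive (Proposition \ref{mono}). We verify these conditions only for $K$ near $1$, and we do not compute $K_0$. For larger $K$, Theorem \ref{hom} shows that the best exponent is at most $\alpha_*$ and that no homogeneous example does better. We do not know whether a non-homogeneous example can.
\end{remark}

\subsection{The weighted elliptic equations in the plane}
For $n=2$, problem \eqref{ode} is autonomous and the restriction on $K$ can be removed.

\begin{theorem}\label{plane}
Let $n=2$, $\theta>0$ and $K>1$. Then \eqref{est} holds for every bounded weak solution of \eqref{eq}--\eqref{ell}, and the exponent cannot be increased. It is the unique root $\alpha$ of
\begin{equation}\label{int}
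\int_0^{\pi/2}\frac{d\omega}{H(\omega)}=\frac\pi2 .
\end{equation}
\end{theorem}

As $\theta\downarrow0$, the root of \eqref{int} tends to the value $1/K$ of \cite{PS}. The weight $|x|^2$ in the plane is the one that arises from the three-dimensional insulated conductivity problem \cite{DLY}.

Several classical ideas enter the proofs. Differentiating the energy in the radius is the method of \cite{PS}. Rearranging the solution on spheres and following the flux through its superlevel sets goes back to Baernstein and Talenti \cite{B,T}. The function $\omega$ is a Pr\"ufer angle. The planar proof is a form of the length--area method \cite{AIM}, and it uses unimodal boundary data as in \cite{AN}.

Section \ref{S2} constructs the extremal solution and proves Theorem \ref{hom}. Theorems \ref{main} and \ref{plane} are proved in Sections \ref{S3} and \ref{S4}, respectively.

\section{The extremal profile and its application to homogeneous solutions}\label{S2}

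Let $\Sigma=\mathbb S^{n-1}$, and let $\sigma$ be its surface measure divided by $|\mathbb S^{n-2}|$. Perimeters are normalized in the same way. With $I(\phi)=\sin^{n-2}\phi$, a cap of radius $\phi$ has measure $\int_0^\phi I$ and perimeter $I(\phi)$.

Write $t=\log|x|$, $E=|x|\nabla u$ and $J=AE$. The subscripts $r$ and $T$ denote radial and tangential components, so that $E_r=\partial_tu$ and $E_T=\nabla_\Sigma u$. Away from the origin, \eqref{eq} reads
\begin{equation}\label{cyl}
\partial_tJ_r+\nu J_r+\dv_\Sigma J_T=0 .
\end{equation}
Since $(K-A)(A-K^{-1})\geq0$, we have
\begin{equation}\label{qc}
|J|^2+|E|^2\leq2c_1J\cdot E .
\end{equation}
Inserting $|J_T|^2\geq2\mu J_T\cdot E_T-\mu^2|E_T|^2$ into \eqref{qc}, we obtain for every $\mu\in[0,1]$
\begin{equation}\label{key}
(1-\mu^2)\big(|E_T|^2+J_r^2\big)+(E_r-\mu J_r)^2\leq2(c_1-\mu)J\cdot E .
\end{equation}
The left side of \eqref{key} is convex, so it can be averaged over level sets. We also use the notation
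\[
a=c_1\beta+c_2\rho,\qquad b=c_1\alpha+c_2\rho,
\]
in which $H=a\sin^2\omega+b\cos^2\omega$.

\begin{lemma}\label{profile}
Let $K\geq1$. For each $\alpha>0$, the equation in \eqref{ode} has a unique solution $\omega_\alpha$ on $[0,\pi)$ that is analytic at $0$ and vanishes there. It is analytic in $(\phi,\alpha,K)$, and $\partial_\alpha\omega_\alpha>0$ for $\phi>0$. There is exactly one $\alpha=\alpha_*$ with $\omega_\alpha(\pi/2)=\pi/2$, and it is analytic in $K$.

For this value, $\omega(\pi-\phi)=\pi-\omega(\phi)$, and the only zero of $\cos\omega$ in $[0,\pi]$ is a simple one at $\pi/2$. Moreover, there is an analytic function $R>0$ on $[0,\pi]$, symmetric about $\pi/2$, such that $U=R\cos\omega$ and $X=IR\sin\omega$ satisfy
\begin{equation}\label{UX}
U'=-aX/I,\qquad X'=bIU,\qquad U(0)=1 .
\end{equation}
\end{lemma}

\begin{proof}
Near $0$ the initial value problem is equivalent to
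\[
\omega(\phi)=\frac1{I(\phi)}\int_0^\phi I(s)\big[H(\omega)+(n-2)\cot s\,(\omega-\sin\omega\cos\omega)\big]ds .
\]
For large $M$, the right side is a contraction on the holomorphic functions with $|\omega|\leq M|\phi|$ in a small disc. This holds uniformly for complex $(\alpha,K)$ near given values. The solution extends to $[0,\pi)$, because the right side of \eqref{ode} is bounded for $\phi$ in compact subsets of $(0,\pi)$. The function $\partial_\alpha\omega$ vanishes at $0$ and solves a linear equation with coefficient $-(n-2)/\phi+O(1)$ and source $\partial_\alpha H>0$. Hence it is positive.

We have $\omega'>0$ whenever $\omega\in\frac\pi2\mathbb Z$, so each such value is crossed at most once. As long as $\phi,\omega\in[0,\pi/2]$,
\begin{equation}\label{bounds}
\alpha+c_2\nu\sin\omega-(n-2)\omega/\phi\leq\omega'\leq K(\alpha+\nu\omega).
\end{equation}
The upper bound gives $\omega_\alpha(\pi/2)<\pi/2$ for small $\alpha$. The lower bound gives $\omega\geq\alpha\phi/(n-1)$, so $\omega_\alpha(\pi/2)>\pi/2$ for large $\alpha$. Thus $\alpha_*$ exists, is unique, and is analytic by the implicit function theorem. The symmetry follows from uniqueness for the initial value problem at $\pi/2$.

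Finally, define $R$ by $R(0)=1$ and
\[
R'/R=-c_1\nu\sin\omega\cos\omega-(n-2)\cot\phi\,\sin^2\omega .
\]
The right side is analytic on $[0,\pi]$ and odd about $\pi/2$. Since $a-b=c_1\nu$, differentiation gives \eqref{UX}.
\end{proof}

At $K=1$ we have $a=\beta$ and $b=\alpha$. Then $U$ is a zonal eigenfunction on $\Sigma$ with eigenvalue $\alpha\beta$ and a single zero. Therefore
\begin{equation}\label{K1}
U=\cos\phi,\qquad\alpha\beta=n-1\qquad\text{when }K=1 .
\end{equation}

For $g\in W^{1,2}(\Sigma)\cap C(\Sigma)$, let $g^*$ be the continuous nonincreasing function on $[0,\pi]$ whose distribution under $I\,d\phi$ equals that of $g$ under $\sigma$. For $h\in L^1(\Sigma)$, let $\langle h\rangle$ be the conditional expectation of $h$ given $g$. We regard it as a function of the level $\ell$, or of $\phi$ through $\ell=g^*(\phi)$. Thus
\[
\int_\Sigma h\,\zeta(g)\,d\sigma=\int_0^\pi\langle h\rangle\,\zeta(g^*)I\,d\phi
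\]
for every bounded Borel function $\zeta$.

\begin{lemma}\label{rearr}
The function $g^*$ is locally absolutely continuous in $(0,\pi)$, and $|(g^*)'|\leq\langle|\nabla_\Sigma g|\rangle$ a.e.
\end{lemma}

\begin{proof}
Let $S\subset\mathbb R$ be a Borel set. By the isoperimetric inequality on $\Sigma$ and the coarea formula,
\[
\int_{\{g^*\in S\}}I\,|dg^*|\leq\int_S\mathrm{Per}\{g>\ell\}\,d\ell=\int_{\{g^*\in S\}}\langle|\nabla_\Sigma g|\rangle I\,d\phi .
\]
The measure $dg^*$ vanishes on the intervals where $g^*$ is constant, and $g^*$ is injective outside them. Hence $|dg^*|\leq\langle|\nabla_\Sigma g|\rangle\,d\phi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hom}]
\noindent{\bf Step 1.} We prove $(a)$. Let $\alpha=\alpha_*$, let $\phi$ be the angle between $x$ and $e_n$, and put $y=X/I=R\sin\omega$. Set $u=|x|^\alpha U(\phi)$. In the frame $(e_r,e_\phi)$,
\[
E=|x|^\alpha(\alpha U,-ay),\qquad\text{and we define}\qquad J=|x|^\alpha(bU,-\beta y).
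\]
The field $J$ is locally Lipschitz away from the origin, and \eqref{UX} gives \eqref{cyl}. Moreover,
\begin{align*}
|x|^{-2\alpha}\big(|J|^2+|E|^2-2c_1J\cdot E\big)
&=(a-c_1\beta)^2y^2+(b-c_1\alpha)^2U^2-c_2^2(\beta^2y^2+\alpha^2U^2)\\
&=c_2^2\big(\rho^2R^2-\beta^2y^2-\alpha^2U^2\big)=0 .
\end{align*}
Hence $|J-c_1E|=c_2|E|$. Let $S$ be the reflection taking $c_2E$ to $J-c_1E$, or the identity where these vectors coincide. Then $A=c_1\mathrm{Id}+c_2S$ is symmetric and homogeneous of degree zero, its eigenvalues lie in $\{K^{-1},K\}$, and $AE=J$. The energy of $u$ is finite, and the flux on $\partial B_r$ is $O(r^{\beta})$ in total variation. So $u$ is a weak solution in $B_1$.

\noindent{\bf Step 2.} We turn to $(b)$. Write $u=|x|^\gamma g$, and suppose that $\gamma<\alpha_*$. From now on $\beta,\rho,a,b,H$ are formed with $\gamma$ in place of $\alpha$, and $E,J$ are restricted to $\Sigma$. Since $u(0)=0$, the strong maximum principle shows that $g$ changes sign. After replacing $u$ by $-u$ if necessary, $f=g^*$ is positive on $[0,\phi_0)$ and vanishes at some $\phi_0\in(0,\pi/2]$. Put
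\[
v=-f',\qquad j=\langle J_r\rangle,\qquad\chi=\int_0^\phi Ij,\qquad y=\chi/I .
\]
Equation \eqref{cyl} becomes $\beta J_r+\dv_\Sigma J_T=0$, and in particular $\int J_r\,d\sigma=0$. Testing with $Z(g)$, where $Z'=\zeta$ is bounded, we get
\[
\int_\Sigma\zeta(g)J_T\cdot E_T\,d\sigma=\beta\int_{\mathbb R}\zeta(\ell)\int_{\{g>\ell\}}J_r\,d\sigma\,d\ell=\beta\int_0^\pi\zeta(f)\chi v\,d\phi .
\]
Hence $\langle J_T\cdot E_T\rangle=\beta yv$ a.e. On intervals where $f$ is constant, both sides vanish. Now average \eqref{key}, using $E_r=\gamma g$, Jensen's inequality and Lemma \ref{rearr}. For a.e. $\phi$ and all $\mu\in[0,1]$, we find
\begin{equation}\label{ellipse}
(1-\mu^2)v^2-2(c_1-\mu)\beta yv+(j-c_1\gamma f)^2-c_2^2\gamma^2f^2\leq0 .
\end{equation}
The choice $\mu=0$ gives
\begin{equation}\label{crude}
v+|j|\leq C(y^++f)\quad\text{on }(0,\phi_0).
\end{equation}
Thus $|\chi'|\leq C(|\chi|+I)$. Since $\chi(0)=0$, Gronwall's inequality shows that $y$ is bounded on $(0,\phi_0)$.

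\noindent{\bf Step 3.} Let $z=y/f$ on $(0,\phi_0)$. Evaluate $\rho,a,b$ at $\omega=\arctan z$, and take $\mu=\beta/a\in(0,1)$. The left side of \eqref{ellipse} is a convex function of $(v,j)$. At the point $(ay,bf)$ it vanishes, and its gradient there is $2c_2\rho\,(y,f)$. Hence $yv+fj\leq ay^2+bf^2$, which means that
\[
(Iz)'\leq I\,(1+z^2)H(\arctan z).
\]
Since $\gamma<\alpha_*$, the function $z_\gamma=\tan\omega_\gamma$ is bounded on $[0,\pi/2]$. It satisfies the same relation with equality. Both $Iz$ and $Iz_\gamma$ vanish at $0$, and $z$ is bounded on $(0,\phi_1]$ for each $\phi_1<\phi_0$. Gronwall's inequality for $I(z-z_\gamma)^+$ therefore gives $z\leq z_\gamma\leq C$ on $(0,\phi_0)$. Then \eqref{crude} yields $-f'\leq Cf$, so $f(\phi_0)>0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Remark \ref{exp}]
Let $\theta=0$. Differentiate $(IU'/a)'+bIU=0$ with respect to $K$ at $K=1$ and test with $U$. There $\partial_Ka=\partial_Kb=\partial_K\alpha_*+\rho$, so
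\[
\int_0^\pi IR^2(\partial_K\alpha_*+\rho)\,d\phi=0 .
\]
By \eqref{K1} we have $R\rho=1$ and $(n-1)^2R^2=1+n(n-2)\cos^2\phi$. The mean of $R^2$ over $\Sigma$ is $1/(n-1)$, and this gives $C_n$. Strict concavity of the square root shows that $C_n$ exceeds the mean of $(n-1)x_n^2+(1-x_n^2)$, which is $2(n-1)/n$. The radial matrix has the exponent given by $\alpha(\alpha+n-2)=(n-1)K^{-2}$, whose slope is this last number.

For large $K$, \eqref{bounds} gives $\omega(\pi/4)\geq c\alpha_*$ and $\omega'\geq cK\omega$ on $[\pi/4,\pi/2]$. Hence $\alpha_*\leq Ce^{-cK}$.
\end{proof}

\section{Regularity for solutions to elliptic equations with small ellipticity ratio}\label{S3}

From now on $\alpha=\alpha_*$. In this section $\rho,a,b$ are evaluated along the solution $\omega$ of \eqref{ode}, so they are functions of $\phi\in[0,\pi]$. Put
\[
\mu=\frac\beta a\in(0,1],\qquad\tilde a=c_1+\frac{c_2\beta}\rho,\qquad\tilde b=c_1+\frac{c_2\alpha}\rho ,
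\]
and define three weights by $\Theta(0)=1$ and
\[
\frac{\Theta'}\Theta=-c_2(\beta^2-\alpha^2)\frac{\sin\omega\cos\omega}\rho,\qquad F=\mu\tilde a\Theta,\qquad G=\nu\mu\Theta-F'\tan\omega .
\]
All three are symmetric about $\pi/2$. In particular $F'(\pi/2)=0$, so Lemma \ref{profile} shows that $\Theta,F,G$ are analytic in $(\phi,K)$ for $\phi\in[0,\pi]$. We have $F>0$, and at $K=1$
\begin{equation}\label{weights1}
\mu=\Theta=F=1,\qquad G=\nu .
\end{equation}

Call $(f,j)$ an admissible pair if $f$ is Lipschitz on $[0,\pi]$, $j$ is bounded and $\int_0^\pi Ij=0$. For such a pair put
\[
\chi=\int_0^\phi Ij,\qquad Y=Gf+F'\chi/I ,
\]
and define the quadratic form
\begin{align*}
\mathcal Q(f,j)={}&\int_0^\pi I\Big[\frac{\mu(F+\Theta)}2\big(f'^2+j^2\big)+\mu Yj-\frac{c_1-\mu}{2F}Y^2-\alpha Gf^2\Big]d\phi\\
&+(\alpha+\beta)\int_0^\pi F\chi f'\,d\phi .
\end{align*}
The weights have been chosen so that the extremal solution lies in the kernel of $\mathcal Q$.

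\begin{lemma}\label{kernel}
The pair $(U,bU)$ is admissible, and $\mathcal Q(f+U,j+bU)=\mathcal Q(f,j)$ for every admissible pair $(f,j)$.
\end{lemma}

\begin{proof}
\noindent{\bf Step 1.} Using $c_1^2-c_2^2=1$, one checks that
\begin{equation}\label{alg}
\begin{gathered}
c_1a-\beta=c_2\rho\tilde a,\qquad a^2-\beta^2=c_2\rho(\beta\tilde a+a),\\
a\tilde b-\tilde ab=\nu,\qquad\beta\tilde b+b=\alpha\tilde a+a,\qquad\beta b-c_2\rho\nu=\alpha a .
\end{gathered}
\end{equation}
The first two identities give
\begin{equation}\label{i1}
(1-\mu^2)F=(c_1-\mu)\mu(F+\Theta).
\end{equation}
The first and the last give
\begin{equation}\label{i2}
\mu b-(c_1-\mu)\nu\mu\Theta/F=\alpha .
\end{equation}
The third gives $bF+\nu\mu\Theta=\beta\tilde b\Theta$. Together with the fourth, this yields
\begin{equation}\label{i3}
\mu(F+\Theta)b+\nu\mu^2\Theta=\alpha F+\beta\Theta .
\end{equation}
Next, $(\beta^2-\alpha^2)\cos^2\omega=\beta^2-\rho^2$ and $(\beta^2-\alpha^2)\sin^2\omega=\rho^2-\alpha^2$. Therefore
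\[
\Theta'U=-(\beta\tilde a-a)\Theta X/I,\qquad\Theta'X=-(b-\alpha\tilde b)\Theta IU .
\]
By \eqref{UX} and the definition of $G$, it follows that $(\Theta X)'=\alpha\tilde b\Theta IU$ and $(FX)'=(\beta\tilde b\Theta-G)IU$. We obtain
\begin{equation}\label{i4}
(\Theta U)'=FU',\qquad\big[(\alpha F-\beta\Theta)X\big]'=-\alpha GIU .
\end{equation}

\noindent{\bf Step 2.} For the pair $(U,bU)$, the function $\chi$ is $X$, which vanishes at $\pi$, and the function $Y$ is $Y_0=\nu\mu\Theta U$. The derivative of $\mathcal Q$ at $(U,bU)$ in the direction $(f,j)$ is
\begin{align*}
\int_0^\pi\Big\{&\mu(F+\Theta)I(U'f'+bUj)+\mu IY_0j+IY\Big[\mu bU-\frac{c_1-\mu}FY_0\Big]\\
&-2\alpha IGUf+(\alpha+\beta)F(Xf'+\chi U')\Big\}d\phi .
\end{align*}
The square bracket equals $\alpha U$ by \eqref{i2}, and $\mu IU'=-\beta X$. By \eqref{i3}, the integrand is
\[
(\alpha F-\beta\Theta)Xf'-\alpha GIUf+(\alpha F+\beta\Theta)U\chi'+\big[\alpha(FU)'+\beta FU'\big]\chi .
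\]
By \eqref{i4}, this is the derivative of $(\alpha F-\beta\Theta)Xf+(\alpha F+\beta\Theta)U\chi$, which vanishes at $0$ and $\pi$. So $(U,bU)$ lies in the kernel of the bilinear form of $\mathcal Q$.
\end{proof}

\begin{lemma}\label{pos}
There is $K_0(n,\theta)>1$ such that, for $1\leq K\leq K_0$,
\begin{equation}\label{crit}
G>0\ \text{on }[0,\pi],\qquad\mathcal Q(f,j)\geq0\ \text{for all admissible pairs with }\int_0^\pi IGf=0 .
\end{equation}
\end{lemma}

\begin{proof}
Write $\|(f,j)\|^2=\int I(f'^2+f^2+j^2)$. On $[0,\pi/2]$ the function $I$ is nondecreasing, so $|\chi|/\sqrt I\leq\int_0^\phi\sqrt I\,|j|$. The same argument applies on $[\pi/2,\pi]$, starting from $\pi$. Hence $\int I(\chi/I)^2\leq C\int Ij^2$. Consequently the form
\[
\mathcal Q(f,j)+M\Big(\int IGf\Big)^2+M\Big(\int IGUf\Big)^2
\]
is bounded with respect to $\|\cdot\|$, and it depends continuously on $K$ in the operator norm.

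Let $K=1$. By \eqref{weights1}, \eqref{K1} and $\int\chi f'=-\int Ijf$, we have
\[
\mathcal Q(f,j)=\int_0^\pi I\big[f'^2-(n-1)f^2+(j-\alpha f)^2\big]d\phi .
\]
The first zonal eigenvalues of $\Sigma$ are $0$, $n-1$ and $2n$, and the first two have eigenfunctions $1$ and $\cos\phi$. Thus, for large $M$, the penalized form is at least $c\|(f,j)\|^2$ with $c>0$.

Fix such an $M$. For $K$ close to $1$, the penalized form remains nonnegative and $G$ remains positive. Now let $\int IGf=0$. By symmetry, $\int IGU=0$. So we can subtract a multiple of $(U,bU)$ from $(f,j)$ in such a way that both penalty terms vanish. By Lemma \ref{kernel}, this does not change $\mathcal Q$.
\end{proof}

We next reduce to analytic coefficients. Extend $A$ by the identity, and convolve it with heat kernels. This gives real-analytic matrices $A_i$ that satisfy \eqref{ell} and converge to $A$ a.e. Let $u_i$ solve the equation with matrix $A_i$ in $B_{3/4}$, with $u_i-u\in W_0^{1,2}(B_{3/4},w)$. Then $\osc u_i\leq\osc u$, and
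\[
\|\nabla(u_i-u)\|_{L^2(w)}\leq K\|(A_i-A)\nabla u\|_{L^2(w)}\to0 .
\]
After rescaling, it therefore suffices to prove
\begin{equation}\label{goal}
\osc_{B_r}u\leq Cr^{\alpha}\osc_{B_1}u,\qquad0<r<1,
\end{equation}
for analytic $A$ and nonconstant $u$, with $C=C(n,\theta,K)$. We make these assumptions in the rest of the paper.

Then $u$ is analytic in $B_1\setminus\{0\}$. It is not constant on any sphere $\partial B_r$, since otherwise it would be constant in $B_r$ and hence everywhere. So $E_T\neq0$ a.e. on each sphere. By the coarea formula, the distribution of $u(t,\cdot)$ under $\sigma$ has a density $m(t,\ell)$. We apply the notation of Lemma \ref{rearr} to $g=u(t,\cdot)$ and put
\[
V(t,\ell)=\sigma\{u(t,\cdot)>\ell\},\qquad\chi(t,\ell)=\int_{\{u(t,\cdot)>\ell\}}J_r\,d\sigma .
\]

\begin{lemma}\label{level}
The functions $V$ and $\chi$ are continuous and belong to $W^{1,1}_{\rm loc}$, with
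\begin{equation}\label{transport}
\partial_tV=m\langle E_r\rangle,\qquad\partial_t\chi+\nu\chi=m\langle J\cdot E\rangle .
\end{equation}
Moreover $\chi\geq0$, $\int_\Sigma J_r\,d\sigma=0$ and, for $r=e^t$,
\begin{equation}\label{energy}
\int_{\mathbb R}\chi(t,\ell)\,d\ell=\frac{r^{-\nu}}{|\mathbb S^{n-2}|}\int_{B_r}wA\nabla u\cdot\nabla u\,dx .
\end{equation}
\end{lemma}

\begin{proof}
Continuity holds because level sets on spheres have measure zero. Clearly $\partial_\ell V=-m$ and $\partial_\ell\chi=-m\langle J_r\rangle$. Let $\zeta(t,\ell)$ be a test function and $Z=\int_{-\infty}^\ell\zeta$. The identity $\iint\partial_t[Z(t,u)]\,d\sigma\,dt=0$ reads
\[
\iint\big(V\partial_t\zeta+\zeta m\langle E_r\rangle\big)\,d\ell\,dt=0 .
\]
Testing \eqref{cyl} with $Z(t,u)$ gives
\[
\iint\big(\chi(\partial_t\zeta-\nu\zeta)+\zeta m\langle J\cdot E\rangle\big)\,d\ell\,dt=0 .
\]
This proves \eqref{transport}.

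Next, test \eqref{eq} with $Z(u)$ times a radial cut-off function tending to the indicator of $B_r$, where $Z$ is a Lipschitz function of $\ell$ alone. We get
\[
|\mathbb S^{n-2}|\,r^\nu\int_\Sigma J_rZ(u)\,d\sigma=\int_{B_r}Z'(u)\,wA\nabla u\cdot\nabla u\,dx .
\]
The choice $Z=1$ gives $\int J_r\,d\sigma=0$. The integral on the left therefore equals $\int\chi Z'\,d\ell$, and the remaining assertions follow.
\end{proof}

For fixed $t$, we identify the level $\ell=u^*(t,\phi)$ with the angle $\phi$, which is determined by $V(t,\ell)=\int_0^\phi I$. Define
\[
\mathcal B(t)=\int_{\mathbb R}F(\phi)\chi(t,\ell)\,d\ell+\frac12\min_{k\in\mathbb R}\int_0^\pi IG\,(u^*-k)^2\,d\phi .
\]

\begin{prop}\label{mono}
Let $K>1$ be any number for which \eqref{crit} holds. Then $e^{-2\alpha t}\mathcal B(t)$ is nondecreasing on $(-\infty,0)$.
\end{prop}

\begin{proof}
\noindent{\bf Step 1.} We first differentiate $\mathcal B$. Locally in $t$, the pair $(V,\chi)$ lies in the convex set $\{|\chi|\leq C\min(V,\sigma(\Sigma)-V)\}$. On this set $F(\phi)\chi$ is a $C^1$ function of $(V,\chi)$, because its derivative in $V$ is $F'\chi/I=O(\sin\phi)$. So the chain rule applies to the first term of $\mathcal B$.

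For the second term, put $\Gamma(V)=\int_0^\phi IG$. Then
\[
\frac12\int_0^\pi IG(u^*-k)^2d\phi=\int_{\mathbb R}(\ell-k)\big[\Gamma(V(t,\ell))-\Gamma(\sigma(\Sigma))\mathbf 1_{\{\ell<k\}}\big]d\ell .
\]
This is a quadratic polynomial in $k$. Its leading coefficient is a positive constant, and its other coefficients are locally absolutely continuous in $t$. Hence its minimum may be differentiated with $k$ frozen at the minimizer $k(t)$.

Set $f=u^*-k(t)$ and $j=\langle J_r\rangle$. By Lemmas \ref{rearr} and \ref{level}, this pair is admissible. It satisfies $\int IGf=0$, and $\int_0^\phi Ij$ is the function $\chi$ above. We now use \eqref{transport}, together with the substitutions $m\,d\ell\to I\,d\phi$ and $d\ell\to-f'\,d\phi$. It follows that $\mathcal B$ is locally absolutely continuous and
\begin{equation}\label{dB}
\mathcal B'-2\alpha\mathcal B=\int_0^\pi I\big[\langle FJ\cdot E+YE_r\rangle-\alpha Gf^2\big]d\phi+(\alpha+\beta)\int_0^\pi F\chi f'\,d\phi .
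\end{equation}

\noindent{\bf Step 2.} On each level set, $F$, $\Theta$, $Y$ and $\mu$ are constant. Since $K>1$, we have $\mu<c_1$. Apply \eqref{key} and \eqref{i1}, and then minimize over the quantity $E_r-\mu J_r$:
\begin{align*}
FJ\cdot E+YE_r&\geq\frac{\mu(F+\Theta)}2\big(|E_T|^2+J_r^2\big)+\frac{F(E_r-\mu J_r)^2}{2(c_1-\mu)}+YE_r\\
&\geq\frac{\mu(F+\Theta)}2\big(|E_T|^2+J_r^2\big)+\mu YJ_r-\frac{c_1-\mu}{2F}Y^2 .
\end{align*}
By Jensen's inequality and Lemma \ref{rearr}, $\langle|E_T|^2+J_r^2\rangle\geq f'^2+j^2$. Inserting these bounds into \eqref{dB}, we obtain $\mathcal B'-2\alpha\mathcal B\geq\mathcal Q(f,j)\geq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{cor}]
Let $K_0$ be given by Lemma \ref{pos}. By \eqref{energy} and the Caccioppoli inequality, $\mathcal B(-1)\leq C(\osc_{B_1}u)^2$. Since $F\geq c>0$, $G>0$ and $\chi\geq0$, Proposition \ref{mono} and \eqref{energy} give
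\[
r^{-\nu}\int_{B_r}w|\nabla u|^2dx\leq C\mathcal B(\log r)\leq Cr^{2\alpha}\big(\osc_{B_1}u\big)^2,\qquad0<r\leq e^{-1}.
\]
By the weighted Poincar\'e inequality and local boundedness, the left side is at least $c(\osc_{B_{r/2}}u)^2$. This proves \eqref{goal}, and hence \eqref{est}. For $\theta=0$, solutions are locally bounded and the estimate applies in every ball, which gives the corollary. In both statements, optimality follows from Theorem \ref{hom}$(a)$.
\end{proof}

\section{Regularity for solutions to weighted elliptic equations in the plane}\label{S4}

Let $n=2$, so that $\nu=\theta$. In this section $\phi\in\mathbb R/2\pi\mathbb Z$ is the polar angle, and $J_T$ is the component of $J$ along $e_\phi$. Separating variables in \eqref{ode} gives \eqref{int}. As before, $A$ is analytic.

Since $\int J_r\,d\phi=0$, equation \eqref{cyl} provides a single-valued stream function $\Psi$ in the punctured disc, with
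\[
\partial_\phi\Psi=e^{\nu t}J_r,\qquad\partial_t\Psi=-e^{\nu t}J_T .
\]
On the annulus $\{r/2<|x|<2r\}$, the function $r^{-\nu}\Psi$ solves a uniformly elliptic equation. Its Dirichlet integral there is at most $C(\osc u)^2$ by the Caccioppoli inequality. Summing oscillations over dyadic annuli, we see that $\Psi$ has a limit at the origin. We normalize
\begin{equation}\label{Psi}
u(0)=\Psi(0)=0,\qquad\text{so that}\qquad|\Psi|\leq C|x|^\nu\osc_{B_1}u\quad\text{in }B_{1/2}.
\end{equation}
Call $u$ unimodal if its boundary values are Lipschitz, strictly increasing for $\phi\in(0,\pi)$ and strictly decreasing for $\phi\in(\pi,2\pi)$.

\begin{lemma}\label{homeo}
If $u$ is unimodal, then $W=(u,\Psi)$ is an orientation-preserving homeomorphism of $B_1$ onto its image.
\end{lemma}

\begin{proof}
Near $\partial B_1$ we have $\nabla u\in L^p$ for all finite $p$, so $W$ is continuous on $\overline{B_1}$. Its Jacobian in $(t,\phi)$ is $e^{\nu t}J\cdot E\geq0$. By \eqref{qc}, $W$ is locally quasiregular in the punctured disc. It is nonconstant, and therefore open there \cite{AIM}.

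The curve $W(\partial B_1)$ consists of two graphs over the first axis. So it has measure zero, and its winding number about any other point is at most $1$. By the degree formula and Sard's theorem, almost every point has at most one preimage. An open map with this property is injective, so $W$ is injective on the punctured disc.

If $W(x)=0$ for some $x\neq0$, then the image of a small neighborhood of $x$ would contain the images of all points near the origin. This is impossible. Hence $W$ is injective in $B_1$.
\end{proof}

For unimodal $u$ we may therefore write
\[
(u,e^{-\nu t}\Psi)=e^{L}(\cos\omega,\sin\omega),
\]
where $L(t,\phi)$ and $\omega(t,\phi)$ are smooth and $\omega$ increases by $2\pi$ around each circle. Below, $\rho$ and $H$ are the functions \eqref{H}, evaluated at this $\omega$.

\begin{lemma}\label{mono2}
There are smooth $2\pi$-periodic functions $h>0$ and $N$, depending only on $\theta$ and $K$, such that
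\[
\mathcal M(t)=\int_0^{2\pi}\big[(L-\alpha t)\,h(\omega)\,\partial_\phi\omega-N(\omega)\big]d\phi
\]
is nondecreasing for every unimodal solution.
\end{lemma}

\begin{proof}
Express the vectors $e^{-L}(-\partial_\phi u,J_r)$ and $e^{-L}(-J_T,\partial_tu)$ in the orthonormal frame $(\sin\omega,\cos\omega)$, $(\cos\omega,-\sin\omega)$. Their coordinates are
\[
p=(\partial_\phi\omega,-\partial_\phi L),\qquad q=(\partial_tL+\nu\sin^2\omega,\ \partial_t\omega+\nu\sin\omega\cos\omega).
\]
Then \eqref{qc} says that $D(p,q):=|p|^2+|q|^2-2c_1p\cdot q\leq0$. Put
\[
q_0=(\alpha+\nu\sin^2\omega,\ \nu\sin\omega\cos\omega),\qquad p_0=c_1q_0+(c_2\rho,0).
\]
We have $|q_0|=\rho$, so $D(p_0,q_0)=0$. The first component of $p_0$ is $H$.

Let $\kappa=(\alpha+\nu\sin^2\omega)/H$, which lies in $(0,1/c_1)$. Expand $D$ about $(p_0,q_0)$, and use $|p-p_0|^2+|q-q_0|^2\geq2\kappa(p-p_0)\cdot(q-q_0)$. This gives
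\[
(c_1-\kappa)\,p\cdot(q-q_0)\geq(p_0-c_1q_0)\cdot(p-p_0)+(q_0-\kappa p_0)\cdot(q-q_0).
\]
Here $q-q_0=(\partial_tL-\alpha,\partial_t\omega)$, and the first component of $q_0-\kappa p_0$ vanishes by the choice of $\kappa$. Dividing by $c_2\rho H$, we obtain
\begin{equation}\label{cal}
h(\omega)\big[(\partial_tL-\alpha)\partial_\phi\omega-\partial_\phi L\,\partial_t\omega\big]-N'(\omega)\partial_t\omega\geq\frac{\partial_\phi\omega}{H(\omega)}-1,
\end{equation}
where
\[
h=\frac{c_1-\kappa}{c_2\rho H},\qquad N'=\frac{(1-c_1\kappa)\nu\sin\omega\cos\omega}{c_2\rho H}.
\]
The function $N'$ is odd and periodic, so its primitive $N$ is periodic. The integral of the left side of \eqref{cal} over $\phi$ is $\mathcal M'(t)$. The integral of the right side is $\int_0^{2\pi}d\omega/H-2\pi$, which vanishes by \eqref{int}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{plane}]
By Theorem \ref{hom}$(a)$, only \eqref{goal} remains to be proved. Let $\osc_{B_1}u=1$.

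\noindent{\bf Step 1.} We reduce to unimodal solutions. By the Caccioppoli inequality, there is $r_0\in(1/2,3/4)$ such that $g=u|_{\partial B_{r_0}}$ satisfies $\int|g'|\,d\phi\leq C$. Define $g_1$ by
\[
g_1'=M_1(1+|g'|)\ \text{ on }(0,\pi),\qquad g_1'=-M_2(1+|g'|)\ \text{ on }(\pi,2\pi),
\]
where $M_1,M_2\in[1,C]$ are chosen to make $g_1$ periodic. The solutions in $B_{r_0}$ with boundary values $g+g_1$ and $g_1$ are both unimodal. Their oscillations are at most $C$, and their difference is $u$. After rescaling, we may thus assume that $u$ is unimodal.

\noindent{\bf Step 2.} By Lemma \ref{homeo}, the map $\phi\mapsto(u,e^{-\nu t}\Psi)$ is a positively oriented Jordan curve around $0$ for each $t$. Put $\bar h=\int_0^{2\pi}h$. Apply Green's formula to the regions between this curve and the circles of radii $e^{\min L}$ and $e^{\max L}$. Since $h>0$, we get
\[
\bar h\min_\phi L\leq\int_0^{2\pi}L\,h(\omega)\,\partial_\phi\omega\,d\phi\leq\bar h\max_\phi L .
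\]
Together with \eqref{Psi}, this gives $\mathcal M(-1)\leq C$. Lemma \ref{mono2} then yields
\[
\min_\phi L(t,\phi)\leq\alpha t+C\qquad\text{for }t\leq-1 .
\]

\noindent{\bf Step 3.} Let $|x|=r\leq e^{-1}$. On the disc $\Delta=B_{r/2}(x)$, the map $\Phi=(u,r^{-\nu}\Psi)$ is injective, omits $0$, and is quasiconformal with a constant depending only on $\theta$ and $K$. The local quasisymmetry of quasiconformal maps \cite[Chapter 3]{AIM} gives
\[
|\Phi(y)-\Phi(x)|\leq C\,\mathrm{dist}\big(\Phi(x),\partial\Phi(\Delta)\big)\leq C|\Phi(x)|\qquad\text{for }|y-x|\leq r/4 .
\]
Chaining such discs around $\partial B_r$, we find $\max_\phi L\leq\min_\phi L+C$. Hence $|u|\leq Cr^\alpha$ on $\partial B_r$, and \eqref{goal} follows.
\end{proof}

\end{document}
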